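# Nonuniqueness for gradient-degenerate elliptic equations with a smooth nonnegative source

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet problem for $|Du|^\gamma\Delta u=f$ can have a continuum of viscosity solutions, for every $\gamma>0$ and every dimension $n\ge2$. The same holds, for $n\ge3$, for the normalized $p$-Laplacian with any $p\in(1,\infty]\setminus\{2\}$ and for the infinity Laplacian. In our examples the domain is a ball, the boundary value is zero, and $f$ is smooth and positive except at one point.

## 1. Introduction

Put $\Delta_\infty u=D^2u[Du,Du]$, $\Delta^N_\infty u=|Du|^{-2}\Delta_\infty u$ and $\Delta_p^N=\Delta+(p-2)\Delta^N_\infty$. For $\gamma\ge0$ and $1<p\le\infty$ consider
$$G[u]:=|Du|^\gamma\Delta_p^Nu=f\ \text{ in }B_1\subset\mathbb R^n,\qquad u=0\ \text{ on }\partial B_1.\tag{1.1}$$
Solutions are continuous viscosity solutions [CIL], and subsolutions satisfy $G\ge f$. If $\gamma=0$, the semicontinuous envelopes of $G$ are used where the gradient vanishes.

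The case $p=2$ is the model for the degenerate fully nonlinear equations of Birindelli–Demengel [BD] and Imbert–Silvestre [IS]. It is also the model for the free transmission problems of Huaroto–Pimentel–Rampasso–Święch [HPRS] and De Filippis [DF], for which existence and $C^{1,\alpha}$ regularity are known. The case $\gamma=0$ describes tug-of-war games with a running payoff. This paper concerns uniqueness.

**Previously known results.**

- Uniqueness holds if $f>0$ or $f<0$ [BD, KMP, LW1, LW2, PSSW], and if $f\equiv0$ [IS, J, JLM].
- For $p=\infty$ it can fail when $f$ changes sign [PSSW, LW1].
- For $\Delta_\infty^N$, Armstrong and Smart [AS] proved uniqueness for the source $f+c$, for all but countably many constants $c$. They also proved uniqueness for their finite difference equation whenever $f\ge0$.

I know of no earlier counterexample with $p<\infty$, and of none with $f\ge0$. The first open problem in Parviainen's notes [P, §7] is uniqueness for $\Delta_p^Nu=f$ when $f$ changes sign or $f\ge0$, and for $\Delta_\infty^Nu=f$ when $f\ge0$. We answer all three questions negatively.

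**Theorem 1.** *Assume one of the following:*

- *(a) $n\ge2$, $p=2$, $\gamma>0$;*
- *(b) $n\ge3$, $1<p<\infty$, $p\ne2$, $\gamma=0$;*
- *(c) $n\ge3$, $p=\infty$, $\gamma\ge0$.*

*Then there is $f\in C^\infty(\overline B_1)$, with $f(0)=0$ and $f>0$ elsewhere, for which (1.1) has a continuum of nonpositive solutions.*

One zero of $f$ is the least possible, since uniqueness holds for $f>0$. We do not treat (b) and (c) in the plane.

**Corollary 2.** *Let $n\ge2$ and $0<p^+<q$, and let $a\ge0$ be constant. Consider the free transmission problem of [DF] with $F=-\operatorname{tr}$, whose positive phase is $(|Du|^{p^+}+a|Du|^q)F(D^2u)=f$. For some smooth $f\ge0$ it has a continuum of positive solutions in $B_1$ with boundary value $1$.*

**Method.** We construct $u,v$ with equal boundary values, $u(0)>v(0)$, and $G[u]>\max(G[v],0)$ away from the origin. We start from radial functions with $Dv=\lambda Du$, $\lambda>1$. These violate the inequality, and we repair it at small scales.

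For $p=\infty$ we add oscillations, in the spirit of Nash [N]. For $p<\infty$ we concentrate $\Delta_pu$ into small particles, as in dilute composite materials, and then repeat the operation inside the particles. The best ratio of the masses of $\Delta_pv$ and $\Delta_pu$ obtainable in this way is a viscosity supersolution of an elliptic equation in the gradient variables. We estimate it by barriers. Quantitative bounds on the construction make $f$ smooth.

**Notation.** In Section 3 and Lemma 5 there is a parameter $M\ge2$. There, $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le M^CY$ with $C=C(n,p,\gamma)$, and a "small" parameter is a sufficiently high power of $1/M$.

## 2. Reduction to thin shells

Write $r=|x|$ and $t=1/r$. Fix a smooth $\beta:[10,\infty)\to(0,1]$ such that:

- $\beta\ge t^{-2}$ and $\int\beta<\infty$;
- $\beta=1$ within distance $k^{-2}$ of each integer $k$;
- each derivative of $\beta$ has polynomial growth.

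Given $1<\lambda_-<\lambda_+$, take an integer $k_0\ge10$ so large that $\lambda:=\lambda_-\exp\int_{k_0}^t\beta\le\lambda_+$ for all $t\geq k_0$. On $B=B_{1/k_0}$ let $u_0,v_0$ be the radial functions vanishing on $\partial B$ with
$$u_0'(r)=r^{-\frac{n-1}{p-1}}e^{-1/r},\qquad v_0'=\lambda u_0'.$$
The power of $r$ is omitted if $p=\infty$. Then $v_0(0)<u_0(0)<0$. Let $\Omega_k=\{k<t<k+1\}$.

**Proposition 3.** *In each case of Theorem 1 one can choose $\lambda_\pm$ with the following property. For every $k\ge k_0$ there are $u,v\in C^3(\Omega_k)$, equal to $e^ku_0,e^kv_0$ near $\partial\Omega_k$, such that*
$$|D^ju|,|D^jv|\le M\quad(j=1,2,3),\qquad |Du|,\ |Dv|,\ G[u],\ G[u]-G[v]\ \ge 1/M,\tag{2.1}$$
*where $M=M_k\ge2$ and $\log M_k=o(k)$.*

**Proof of Theorem 1.** Multiply these pairs by $e^{-k}$ and glue them. The resulting $u,v$ extend to $C^2(\overline B)$, with vanishing gradients and Hessians at $0$. They satisfy $v(0)=v_0(0)<u_0(0)=u(0)<0$. They have no other critical points, so they are nonpositive.

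Let $\tilde f$ be the average of $G[u]$ and $\max(G[v],0)$. On $\Omega_k$ and the adjacent shells, $\tilde f$ and its Lipschitz constant are at most $e^{-(1+\gamma)k+o(k)}$. Its distance from each of the two averaged functions is at least $e^{-(1+\gamma)k-o(k)}$. Mollify there at a scale $e^{-o(k)}$, and patch with a partition of unity in $t$. This gives $f$, smooth away from $0$, with
$$\max(G[v],0)<f<G[u],\qquad |D^jf|\le e^{-(1+\gamma)k+o(k)}\ \text{ on }\Omega_k\ \text{ for each }j.$$
Hence $f$ extends smoothly by $f(0)=0$.

Comparison holds in $B\setminus\{0\}$, with $0$ counted as a boundary point, because $f>0$ there. (Puncturing is used similarly in [CJ].) We recall the argument. Suppose a subsolution $w_1$ and a supersolution $w_2$ violate comparison. For some $\sigma>1$, the function $\sigma w_1-w_2$ attains its maximum only at interior points. Let $(x_j,y_j)$ maximize $\sigma w_1(x)-w_2(y)-j|x-y|^4$. For large $j$ we have $x_j\ne y_j$, since otherwise the subsolution test gives $f(x_j)\le0$. Then [CIL, Theorem 3.2] gives $\sigma f(x_j)\le f(y_j)$, a contradiction as $j\to\infty$.

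Fix $c\in[v(0),u(0)]$. In $B\setminus\{0\}$, the function $\frac c{u(0)}u$ is a subsolution and $\frac c{v(0)}v$ is a supersolution. They have the same boundary values. Perron's method [CIL, §§4, 9] gives a continuous solution $w_c$ between them.

Since $w_c=c+o(|x|^2)$, a test function touching $w_c$ from above at $0$ has zero gradient and nonnegative Hessian. One touching from below has zero gradient and nonpositive Hessian. As $f(0)=0$, the function $w_c$ is a solution at $0$ too. The $w_c$ are distinct, and we rescale $B$ to $B_1$. ∎

**Proof of Corollary 2.** Take $u,v,f$ on $B_1$ from case (a) with $\gamma=p^+$, and let $G_a[w]=(1+a|Dw|^{q-\gamma})G[w]$. Replace $(u,v,f)$ by $(\tau u,\tau v,\tau^{1+\gamma}f)$ with $\tau$ small. For $c$ in the upper half of $[v(0),u(0)]$, the two barriers above are barriers for $G_a$ as well. The same argument gives solutions $w_c\le0$ of $G_a[w]=f$. The functions $1-w_c$ are the required solutions. ∎

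## 3. Proposition 3 for $p=\infty$

**Lemma 4.** *Let $n\ge3$ and $p=\infty$. There is $c_0=c_0(n)>0$ with the following property. Let $u,v\in C^3(\Omega)$, with $\Omega$ bounded and open, satisfy all the bounds (2.1) except the one on $G[u]-G[v]$. Assume $G[v]\le(1+c_0)G[u]$, and that at each point at least one of the following holds:*

1. *$G[u]-G[v]\ge1/M$;*
2. *$|Du\wedge Dv|\ge1/M$ and $\operatorname{dist}(x,\partial\Omega)\ge1/M$.*

*Then $u,v$ can be changed on a compact subset of $\Omega$ so that (2.1) holds with $M^C$ in place of $M$.*

**Proof.** Let $\delta$ be small, $\ell=\delta^{3/2}$, and $x_j=\ell j$ for $j\in\mathbb Z^n$. Take $\chi_j=\chi((x-x_j)/\ell)$ with $0\le\chi\in C_c^\infty((-1,1)^n)$ and $\sum\chi_j^3=1$. Let $N_j\in\{1,10,\dots,10^{2^n-1}\}$ encode the class of $j$ modulo $2$. Distinct indices with overlapping supports then have different $N_j$.

Call $j$ *active* if $x_j\in\Omega$ and alternative 2 holds there. All sums below are over active indices. Let $e_j$ be the normalized component of $Du(x_j)$ orthogonal to $Dv(x_j)$. Let $e_j'$ be a unit vector orthogonal to both gradients. Put
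$$\phi(s,t)=\cos(s+t)+\cos3s-\cos(4s+t).$$
The mean of $\Delta_\infty\phi$ equals the mean of $-\phi_{ss}\phi_t^2$, which is $-9/2$. Define
$$\phi_j(x)=A_jN_j^{-4/3}\phi(N_je_j\cdot x,\,N_je_j'\cdot x),\qquad \tfrac92A_j^3=2c_0\big(G[u]\,|Dv|^{2-\gamma}\big)(x_j),$$
$$\tilde v=v+\delta^4\sum\chi_j\,\phi_j(x/\delta^3).$$
With $W=\sum\chi_jD\phi_j$, and all $\phi_j$ evaluated at $x/\delta^3$,
$$D\tilde v=Dv+\delta W+O(\delta^{5/2}),$$
$$D^2\tilde v=D^2v+\delta^{-2}\sum\chi_jD^2\phi_j+2\delta\sum\operatorname{sym}(D\chi_j\otimes D\phi_j)+O(\delta).$$
On $\operatorname{supp}\chi_j$, the projection of $Dv$ onto $\operatorname{span}(e_j,e_j')$ is $O(\ell)$. Therefore
$$\Delta_\infty\tilde v=\Delta_\infty v+H+O(\delta^{1/2}),\qquad H=\sum\chi_jD^2\phi_j[W,W].$$

Expand $H$ into terms $B\cos(q\cdot x/\delta^3)$. Each $B$ is a constant times $\chi_{j_1}\chi_{j_2}\chi_{j_3}$, and
$$q=\sum_{i=1}^3N_{j_i}(m_ie_{j_i}+m_i'e_{j_i}'),\qquad (m_i,m_i')\in\pm\{(1,1),(3,0),(4,1)\}.$$
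On $\operatorname{supp}B$ we have
$$q\cdot Du=\Big(\sum_i N_{j_i}m_i\Big)\frac{|Du\wedge Dv|}{|Dv|}+O(\ell).$$

Suppose the integer in parentheses vanishes. If the $N_{j_i}$ were not all equal, the terms with the largest value $N$ would sum to a multiple of $N$, and the others to at most $0.8N$ in modulus. Both sums would then vanish, although one of them is a single nonzero term. So the three indices coincide. Then $\{m_i\}=\pm\{1,3,-4\}$, and $q=0$. It follows that
$$H=-\tfrac92\sum A_j^3\chi_j^3+H_1,\qquad H_1=\sum B\cos(q\cdot x/\delta^3),$$
where $|q\cdot Du|\gtrsim1$ on the support of each term of $H_1$.

For each such term, let $c_B$ be the value of $(|Dv|/|Du|)^{\gamma-2}(q\cdot Du)^{-2}$ at one point of $\operatorname{supp}B$. Set $\tilde u=u-\delta^6\sum c_BB\cos(q\cdot x/\delta^3)$. Then
$$G[\tilde u]=G[u]+|Dv|^{\gamma-2}H_1+O(\ell),$$
$$G[\tilde u]-G[\tilde v]=G[u]-G[v]+2c_0G[u]\sum\chi_j^3+O(\delta^{1/2}).$$
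Since $|Dv|^{\gamma-2}|H_1|\le C(n)c_0G[u]$, a suitable $c_0$ gives $G[\tilde u]\gtrsim1$.

If every index with $\chi_j(x)\ne0$ is active, then $G[\tilde u]-G[\tilde v]\ge c_0G[u]-O(\delta^{1/2})$ at $x$. Otherwise alternative 1 holds at $x$ or at a neighbouring lattice point, and the difference is at least $1/M-O(\delta^{1/2})$. The remaining bounds are immediate. ∎

**Proof of Proposition 3 in case (c).** Choose $\lambda_+^{1+\gamma}\le1+c_0$. Use the $O$-notation with $M=k$, and let $\varepsilon$ be small. Regard $\sigma=1-\beta$ as a function of $r$. Set
$$e(r)=(\cos r,\sin r,0,\dots,0),\quad g=e(r)\cdot\tfrac xr,\quad \varphi=e'(r)\cdot\tfrac xr,\quad s=\sqrt{1-g^2}.$$
Then $\partial_rg=\varphi$, $\partial_r\varphi=-g$ and $|\varphi|\le s$. The tangential gradient of $g$ has length $s/r$. Define
$$\tilde r=r+\varepsilon^2r^{-2}\sigma(r)\cos(\varphi/\varepsilon),\qquad u=e^ku_0(\tilde r),\qquad v=e^kv_0(\tilde r)+\varepsilon\sigma(\tilde r)g.$$
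Nothing changes within distance $\gtrsim1$ of $\partial\Omega_k$, where $\sigma=0$. We have
$$D\tilde r=Dr+O(\varepsilon),\qquad D^2\tilde r=O(1),\qquad \partial_r^2\tilde r=-r^{-2}\sigma g^2\cos(\varphi/\varepsilon)+O(\varepsilon).$$
Also $u_0''=r^{-2}u_0'$ and $v_0''=\sigma r^{-2}v_0'$. With $G_0=G[e^ku_0]\gtrsim1$ and $\Xi=\sigma(1-g^2\cos(\varphi/\varepsilon))\ge0$, this gives
$$G[u]=G_0(\beta+\Xi)+O(\varepsilon),\qquad G[v]=\lambda^{1+\gamma}G_0\,\Xi+O(\varepsilon).$$
As $\beta\gtrsim1$, we get $G[u]\gtrsim1$ and $G[v]\le(1+c_0)G[u]$.

Where $\sigma\le\varepsilon$ or $s\le\varepsilon^2$, we have $\Xi=O(\varepsilon)$, so $G[u]-G[v]\gtrsim1$. At all other points $\operatorname{dist}(x,\partial\Omega_k)\gtrsim1$ and
$$|Du\wedge Dv|=\varepsilon\sigma(\tilde r)|Du\wedge Dg|\gtrsim\varepsilon^2\big(s/r-O(\varepsilon s)\big)\gtrsim\varepsilon^4.$$
Lemma 4 now gives (2.1) with $M_k=k^C$. ∎

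## 4. Particles

From now on $p<\infty$. Put $\kappa=p-1$, $A(z)=|z|^{p-2}z$, $\Delta_pu=\operatorname{div}A(Du)$ and $\theta_0=p-2-\gamma$. Then $G[u]=|Du|^{-\theta_0}\Delta_pu$, so the inequalities we want are
$$\Delta_pu>0,\qquad \Delta_pv<(|Dv|/|Du|)^{\theta_0}\Delta_pu.$$

A *state* is a pair of gradients $P=(z,y)$ with $z\neq0$. For a pair $U$ of functions write $F[U]=\operatorname{div}\mathbf A(DU)=(\mu,\nu)$, where $\mathbf A$ is one of the following:

- the *exact system* $(A(z),A(y))$, for $y\ne0$;
- the *$h$-system* $\big(A(z),h^{-1}(A(z+hy)-A(z))\big)$, for $z+hy\neq0$;
- its limit at $h=0$, the *linearized system* $(A(z),DA(z)y)$.

The linearization $L_P$ of $F$ at the linear map $Px$ is triangular, with elliptic diagonal entries. The gradient of its fundamental solution $\Gamma_P$ is homogeneous of degree $1-n$ and depends smoothly on $(P,h)$.

Let $\langle x\rangle=(1+|x|^2)^{1/2}$, $\omega=\langle x\rangle^{-n-1/2}$ and
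$$\|g\|_{j,m}=\sup_x\,\langle x\rangle^m\,\big\|g(x+\tfrac12\langle x\rangle\,\cdot)\big\|_{C^{j,1/2}(B_1)}.$$
Let $\mathcal X$ be the Banach space of $g:\mathbb R^n\to\mathbb R^2$ with norm $\|g\|_{1,n+1/2}$. The *potential* $\Phi$ of $g$ is defined, up to a constant, by $D\Phi=D\Gamma_P*g$. The size of the kernel and interior Schauder estimates give $\|D\Phi\|_{2,n-1}\le C\|g\|_{\mathcal X}$, with continuous dependence on $(P,h)$. We have
$$F[Px+\Phi]=g+Q,\qquad Q=\big(D\mathbf A(P+D\Phi)-D\mathbf A(P)\big)D^2\Phi=O(\langle x\rangle^{1-2n}).\tag{4.1}$$
Here $\int Q=0$, because $Q$ is the divergence of a field that is $O(|x|^{2-2n})$.

**Definitions.** A *law* is a smooth function $K$ on an open set $\mathcal O$ of states. Its *margin* is
$$\mathsf m_P(\mu,\nu)=\min\{\mu,\ K(P)\mu-\nu\}.$$
The margin is positively homogeneous and superadditive in $(\mu,\nu)$.

A *$K$-particle at $P\in\mathcal O$* is a $g\in\mathcal X$ such that $U=Px+\Phi$ satisfies
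$$DU\in\mathcal O,\qquad \mathsf m_{DU}(F[U])\ge\delta\omega\quad\text{on }\mathbb R^n$$
for some $\delta>0$. Its *ratio* is $\int g_2/\int g_1=\int\nu/\int\mu$. Let $\hat K(P)$ be the supremum of these ratios.

**Stability.** A particle $g$ remains a particle, with the same ratio, under small changes of $P$, of $h$, and of $K$ in the locally uniform topology. Indeed, $DU$ has relatively compact range in $\mathcal O$, and both $DU$ and $F[U]/\omega$ are bounded and change uniformly little. In particular, $\hat K$ is lower semicontinuous. On a compact set of states, a strict continuous lower bound for $\hat K$ is realized by finitely many $g$.

For the exact and linearized systems we also need quantitative notions.

- A state is *$M$-regular* if its $1/M$-neighbourhood lies in $\mathcal O$, and on that neighbourhood $|K|,|DK|,|z|,|y|,|z|^{-1}\le M$. For the exact system we also require $|y|^{-1}\le M$.
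- A particle has *size at most $M$* if $\|g\|_{\mathcal X}\le M$, $\delta\ge1/M$, and $P$ and all values of $P+D\Phi$ are $M$-regular.
- A pair $U\in C^{3,1/2}_{\rm loc}(\Omega)$ is *$M$-admissible* if, throughout $\Omega$, $DU$ is $M$-regular, $\mu\ge1/M$, and $|D^jU|\le M$ for $j=1,2,3$.
- Such a pair *$M$-obeys $K$* at the points where also $\mathsf m_{DU}(F[U])\ge1/M$.

**Lemma 5 (insertion).** *Consider the exact or the linearized system. Let $\operatorname{diam}\Omega\le M$. Let $U$ be $M$-admissible, and let it $M$-obey $K$ within distance $1/M$ of $\partial\Omega$. Suppose that for every $x\in\Omega$ there is a $K$-particle at $DU(x)$, of size at most $M$, whose ratio $R$ satisfies $R\mu(x)-\nu(x)\ge1/M$.*

*Then some $\tilde U$, equal to $U$ within distance $1/(2M)$ of $\partial\Omega$, $M^b$-obeys $K$ throughout $\Omega$. Here $b=b(n,p)$.*

**Proof.** On the set of $2M$-regular states, $K$ and $D\mathbf A$ are bounded and Lipschitz with constants $\lesssim1$. Let $\ell$ be small and $x_j=\ell j$. Take a partition of unity $\chi_j=\chi((x-x_j)/\ell)$ with $0\le\chi\in C_c^\infty((-1,1)^n)$, so that $\int\chi_j=\ell^n$. For $x_j\in\Omega$ put $P_j=DU(x_j)$, and call $j$ *active* if $\operatorname{dist}(x_j,\partial\Omega)\ge3/(4M)$.

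*Construction.* For active $j$, take the given particle $g_j$, with potential $\Phi_j$, and let $Z_j=\int g_j$. Its first component is $\gtrsim1$, and $|Z_j|\lesssim1$. Choose $\tau_j>0$ so that the first component of
$$E_j=F[U](x_j)-\tau_jZ_j$$
is a sufficiently high power of $1/M$. Then $\tau_j^{\pm1}\lesssim1$, and the hypothesis on $R$ gives $\mathsf m_{P_j}(E_j)\gtrsim1$. For the other $x_j\in\Omega$ put $E_j=F[U](x_j)$, which satisfies the same inequality.

For active $j$ set
$$\rho_j=(\tau_j\ell^n)^{\frac1{n-1}},\qquad \Phi_j^*=\rho_j\Phi_j\Big(\frac{x-x_j}{\rho_j}\Big),\qquad g_j^*=\rho_j^{-1}g_j\Big(\frac{x-x_j}{\rho_j}\Big).$$
The source $g_j^*-\tau_jZ_j\chi_j$ has integral zero. Let $\Psi_j$ be its $L_{P_j}$-potential vanishing at infinity. With $r_j=|x-x_j|$, we have
$$|D^m(\Psi_j-\Phi_j^*)|\lesssim\ell^{2-m}\qquad(1\le m\le3),\tag{4.2}$$
and, for $r_j\ge\ell/2$ and $0\le m\le3$,
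$$|g_j^*|\lesssim(\rho_j/\ell)^{1/2}(\ell/r_j)^{n+1/2},\qquad |D^m\Psi_j|\lesssim\ell^{n+1/2}r_j^{3/2-n-m}.\tag{4.3}$$

Only the last bound needs more than scaling. In the variable $(x-x_j)/\ell$, the source has integral zero and $L^1$ norm $\lesssim1$. Outside $B_{1/4}$ it satisfies the bounds defining $\mathcal X$. Replacing the kernel $D\Gamma(x-\cdot)$ by $D\Gamma(x-\cdot)-D\Gamma(x)$ improves the decay $|x|^{1-n}$ to $|x|^{1/2-n}$. This is the case $m=1$. Integration from infinity and Schauder estimates give the other cases.

Put $\tilde U=U+\zeta\sum\Psi_j$. The cutoff $\zeta$ vanishes within distance $1/(2M)$ of $\partial\Omega$, equals $1$ beyond distance $5/(8M)$, and has $C^3$ norm $\lesssim1$. Within distance $5/(8M)$, (4.3) gives $\tilde U-U=O(\ell^{1/2})$ in $C^3$. So the conclusion holds there.

*Estimate of the margin.* Fix any other $x$, and let $x_j$ be a nearest lattice point. Write $\tilde U=P_jx+\Phi_j^*+S$, with $\Phi_j^*=0$ if $j$ is not active. Summing (4.2) and (4.3) gives, at $x$,
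$$|DS|\lesssim\ell^{1/2},\qquad|D^2S|\lesssim1,\qquad|D^3S|\lesssim\ell^{-1}.$$
In particular, $D\tilde U(x)$ is $2M$-regular. We also have
$$\sum_{i\ne j}|g_i^*|\lesssim\ell^{\frac1{2(n-1)}},\qquad \sum_{i\ne j}|(L_{P_j}-L_{P_i})\Psi_i|\lesssim\sum_{i\neq j} r_i(\ell/r_i)^{n+1/2}\lesssim\ell^{1/2}.$$
Hence $L_{P_j}S=\sum\chi_iE_i+O(\ell^c)$ at $x$, with $c=c(n)\in(0,1/10]$. If $j$ is not active, this gives a margin $\gtrsim1$.

If $j$ is active, put $\rho=\rho_j$, $\bar x=(x-x_j)/\rho$ and $W=\rho^{-1}\omega(\bar x)$. Then
$$F[\tilde U](x)=\rho^{-1}F[P_jx+\Phi_j](\bar x)+\sum\chi_i(x)E_i+O(\mathcal E),$$
$$\mathcal E=\ell^c+\ell^{1/2}\rho^{-1}\langle\bar x\rangle^{-n}+\langle\bar x\rangle^{1-n}.$$
The state $D\tilde U(x)$ is within $O(\ell^{1/2})$ of $P_j+D\Phi_j(\bar x)$. It is within $O(\ell^{1/2}+\langle\bar x\rangle^{1-n})$ of each $P_i$ with $\chi_i(x)\neq0$. Superadditivity therefore gives
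$$\mathsf m_{D\tilde U}(F[\tilde U])\ge M^{-C}(1+W)-M^C\mathcal E.$$
Since $\ell^2\lesssim\rho\lesssim\ell$,
$$\rho^{-1}\langle\bar x\rangle^{-n}=\rho^{-\frac1{2n+1}}W^{\frac{2n}{2n+1}}\lesssim\ell^{-2/5}(1+W),\qquad \langle\bar x\rangle^{1-n}=(\rho W)^{\frac{2n-2}{2n+1}}\lesssim\ell^{2/5}(1+W).$$
Thus $\mathcal E\lesssim\ell^c(1+W)$, and the margin is $\gtrsim1$. Finally, $|D^m\tilde U|\lesssim\ell^{-4}$ for $m=1,2,3$. ∎

**Lemma 6 (transitivity).** *Consider the linearized system. If $K'$ is a law on $\mathcal O'\subset\mathcal O$ and $K'\le\hat K$, then $\widehat{K'}\le\hat K$ on $\mathcal O'$.*

**Proof.** Let $g$ be a $K'$-particle at $P$. Put $g_T=g-(0,\Lambda)\,\omega\,\zeta(x/T)$, where the cutoff $\zeta$ vanishes on $B_1$ and equals $1$ outside $B_2$.

Fix $\Lambda>0$ and let $T\to\infty$. Then $g_T$ stays bounded in $\mathcal X$, its integral tends to $\int g$, and the first two derivatives of its potential converge uniformly. Since $2n-1>n+\frac12$, the function $Q/\omega$ from (4.1) also converges uniformly. Hence $g_T$ is a $K'$-particle for large $T$. If $\Lambda$ was chosen large, its margin for $K$ is also at least a positive multiple of $\omega$ outside $B_{2T}$.

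Let $U$ be the pair associated with $g_T$. On $\overline B_{3T}$ we have $\nu/\mu<K'(DU)\le\hat K(DU)$. By stability and compactness, Lemma 5 applies to $K$ on $B_{3T}$ for some $M$. As $\tilde U-U$ has compact support, $g_T+L_P(\tilde U-U)$ is a $K$-particle at $P$ with the same integral as $g_T$. Let $T\to\infty$. ∎

## 5. Lower bounds for $\hat K$

This section concerns the linearized system, with $U=(u,w)$. Put
$$\xi=z\cdot y/|z|^2,\qquad\eta=|y-\xi z|/|z|.$$
We use laws $K(\xi,\eta)$ that are smooth and even in $\eta$. By orthogonal invariance and homogeneity, $\hat K$ also depends only on $(\xi,\eta)$, and we extend it evenly in $\eta$. There are two further symmetries:

- $w\mapsto sw$, for $s>0$, multiplies $\xi,\eta,\nu$ by $s$;
- $w\mapsto w+cu$ adds $c$ to $\xi$ and $\kappa c\mu$ to $\nu$.

### 5.1. Weak particles

Let $\mu_0\in C_c^\infty$ be a probability density, and let $\mathbb E$ denote integration against $\mu_0$. The map $g\mapsto Q$ is smooth near $0$ in $\mathcal X$ and vanishes to second order. For small $(\varepsilon,\delta)$, the implicit function theorem therefore solves
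$$g+Q=\varepsilon\mu_0\,\big(1,K(P+D\Phi)\big)+\delta\omega\,\big(1,K(P)-1\big).\tag{5.1}$$
For $\varepsilon,\delta>0$ the solution is a particle, since $K\mu-\nu=\delta\omega\,(K(P+D\Phi)-K(P)+1)$. Let $\Phi_\varepsilon$ be the potential at $\delta=0$. Letting $\delta\to0$ gives
$$\hat K(P)\ge\mathbb E\,K(P+D\Phi_\varepsilon).\tag{5.2}$$
In particular, $\hat K\ge K$.

Let $X$ be the gradient of the potential of $\mu_0$ for the operator $DA(z):D^2$. Let $\dot X$ be its derivative with respect to $z$ in the direction $y$. Then
$$D\Phi_\varepsilon=\varepsilon(X,Y)+O(\varepsilon^2),\qquad Y=K(P)X+\dot X.$$

To find $\mathbb E D\Phi_\varepsilon$ to second order we use Noether's identity. Put $V(z)=|z|^p/p$ and $\mu=\Delta_p(z\cdot x+\phi)$. Then
$$\mu\,\partial_i\phi=\operatorname{div}\big[(A(z+D\phi)-A(z))\,\partial_i\phi\big]-\partial_i\big[V(z+D\phi)-V(z)-A(z)\cdot D\phi\big].$$
Both brackets are $O(|x|^{2-2n})$, so $\int\mu D\phi=0$. Differentiating along $(z+ty,\phi+t\psi)$ gives $\int(\nu D\phi+\mu D\psi)=0$. For $\Phi_\varepsilon=(\phi,\psi)$ these identities say
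$$\mathbb ED\phi=0,\qquad \mathbb ED\psi=-\mathbb E\big[(K(P+D\Phi_\varepsilon)-K(P))D\phi\big].$$
Taylor expansion now shows that the right side of (5.2) is $K(P)+\varepsilon^2\mathcal G+O(\varepsilon^3)$, where
$$\mathcal G=\mathbb E\Big[\tfrac12D^2K[(X,Y),(X,Y)]-(D_yK\cdot X)\,DK[(X,Y)]\Big].\tag{5.3}$$

Thus $\mathcal G>0$ implies $\hat K(P)>K(P)$. Since $\mathcal G$ depends only on the second moments of $(X,\dot X)$, it suffices to check positivity on either of two kinds of limiting density.

*Bounded densities.* A bounded compactly supported density is allowed, by mollification.

*Densities on subspaces.* A density on a subspace $\mathbb R^d$ with $d\ge2$ is allowed if the subspace is invariant under $a=DA(z)$ and $\dot a=D^2A(z)[y]$. To see this, use $\mu_L=\mu_0(x')\chi(x''/L)$ with $0\le\chi\in C_c^\infty$. A kernel of degree $1-n$ is integrable on each cylinder $\{|x'|\le R\}$. By dominated convergence and the method of descent, the fields of $\mu_L$ satisfy
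$$(X_L,\dot X_L)(x',Lx'')\to\chi(x'')\,(X,\dot X)(x')\tag{5.4}$$
uniformly for bounded $x'$. The fields on the right are the $d$-dimensional ones. So the second moments converge, up to a positive factor.

**Lemma 7.** *Put $d=\kappa\xi-K$ and*
$$\mathcal DK=d\,\big[K_\xi(K_\xi+1-\kappa)+\kappa K_\eta^2\big]+\tfrac12\Big(d^2+\frac{p^2}{4\kappa}\eta^2\Big)(K_{\xi\xi}+\kappa K_{\eta\eta}).$$
*If $\mathcal DK(P)>0$, then $\hat K(P)>K(P)$. Consequently, if a law $K'$ touches $\hat K$ from below at $P$, then $\mathcal DK'(P)\le0$.*

**Proof.** We may work in the plane, with $z=e_1$ and $y=\xi e_1+\eta e_2$. Then
$$a=\operatorname{diag}(\kappa,1),\qquad \dot a=(\kappa-1)(\xi a+\eta S),\qquad S=e_1\otimes e_2+e_2\otimes e_1.$$
Take $\mu_0$ uniform on the ellipse $a^{1/2}B_1$. We use the classical formula for the potential of an ellipse, in this form: for a positive definite $2\times2$ matrix $b$, the potential of $1_{B_1}$ for $b:D^2$ has gradient $b^{-1/2}x/\operatorname{tr}b^{1/2}$ in $B_1$. Change variables by $a^{1/2}$ and differentiate at $b=I$. On the ellipse this gives
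$$\dot X=-(\kappa-1)\big(\xi+\tfrac12\eta\,a^{-1}S\big)X,\qquad \mathbb E[X\otimes X]=c\operatorname{diag}(1,\kappa),\quad c>0.$$

In complex notation, with $\zeta=\xi+i\eta$,
$$\frac{\zeta+\varepsilon Y}{1+\varepsilon X}=\zeta+\varepsilon Z-\varepsilon^2ZX+O(\varepsilon^3),$$
where $Z=Y-\zeta X$ has components
$$Z_1=-dX_1+\frac{p\eta}{2\kappa}X_2,\qquad Z_2=-dX_2-\frac{p\eta}2X_1.$$
With $\nabla=(\partial_\xi,\partial_\eta)$, formula (5.3) becomes
$$\mathcal G=\mathbb E\big[\tfrac12\nabla^2K[Z,Z]-\nabla K\cdot(ZX)-(\nabla K\cdot X)(\nabla K\cdot Z)\big].$$
The moments are
$$\mathbb E[Z\otimes Z]=c\Big(d^2+\frac{p^2\eta^2}{4\kappa}\Big)\operatorname{diag}(1,\kappa),\quad \operatorname{sym}\mathbb E[X\otimes Z]=-cd\operatorname{diag}(1,\kappa),\quad \mathbb E[ZX]=cd(\kappa-1).$$
Hence $\mathcal G=c\,\mathcal DK$. The last assertion follows from Lemma 6. ∎

### 5.2. The linearized equation

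**Lemma 8.** *In cases (a) and (b), the law $K_0=\theta_0\xi$, defined on all states, satisfies $\hat K_0\ge\kappa\xi$.*

**Proof.** Let $\theta$ be the largest number in $[\theta_0,\kappa]$ such that $\hat K_0\ge\theta\xi$ everywhere. Suppose $\theta<\kappa$.

*Step 1: a criterion.* Take $K=\theta\xi$ and $y=z=e_1$. Then $Y=(1-\kappa+\theta)X$, and (5.3) gives
$$\mathcal G=\theta(\kappa-\theta)\,\mathbb E\big[(\theta+1)X_1^2-X_2^2-\dots-X_n^2\big].\tag{5.5}$$
We claim that this cannot be positive for any density.

Suppose it is. Keep $z=e_1$ and let $y$ vary. At $\delta=0$, the first equation of (5.1) does not involve $y$, and the second is linear in $(y,g_2)$. So, for a fixed small $\varepsilon$, the right side of (5.2) is a linear function $\theta'y_1+b\cdot(y_2,\dots,y_n)$, with $\theta<\theta'<\kappa$. Reflecting $(y_2,\dots,y_n)$ shows that $\hat K\ge\theta'\xi$ everywhere. Lemma 6 then contradicts the maximality of $\theta$.

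For the ellipse of Lemma 7, (5.5) has the sign of $\theta(\theta+2-p)$. This excludes $\theta>\max(0,p-2)$, and it excludes $\theta<0$ when $p=2$. If $n\ge3$, a density on the $(x_2,x_3)$-plane has $X_1=0$ and also excludes $\theta<0$. Two cases remain.

*Step 2: $\theta=\theta_0=p-2>0$ and $n\ge3$.* Here $\theta+1=\kappa$. After rescaling $x_1$, it suffices to find a Newtonian potential $\phi$ on $\mathbb R^3$ with $0\le\Delta\phi\in C_c^\infty$ and
$$T(\phi):=\int\Delta\phi\,(\phi_2^2+\phi_3^2-\phi_1^2)<0.$$
Integration by parts gives $\int\phi_{ii}\phi_j^2=\int\phi_{jj}\phi_i^2$ and $\int\phi_{ii}\phi_i^2=0$. Therefore $T(\phi)=2\int\phi_{22}\phi_3^2$.

Let $m(x_1,x_2)\geq0$ be smooth, radial, and positive exactly on the open unit disc. Let $\phi^0$ be its planar potential. Let $\phi^L$ be the potential of $m\,\chi(x_3/L)$, where $L$ is an integer and the cutoff $\chi$ equals $1$ on $[-1,1]$. By (5.4) and radial symmetry, $T(\phi^L)=o(L)$.

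Outside the disc, $\phi^0$ is a positive multiple of the logarithm, so $\phi^0_{22}<0$ near $(0,1)$. Choose a small closed ball, centred on $\{x_3=0\}$, on which $m>0$ and $\phi^0_{22}<0$. Take a nonzero smooth $\psi$ supported in it, so small that $m+\Delta\psi\ge0$ and $\phi^0_{22}+\psi_{22}<0$ there. Put
$$\phi=\phi^L+\sum_{|j|<L}\psi(\cdot-je_3).$$
Then $\Delta\phi\ge0$. On the supports of the added terms, the first two derivatives of $\phi^L-\phi^0$ tend to zero uniformly. This follows from (5.4), applied to the density and to its derivatives. Hence, for large $L$,
$$T(\phi)=4L\int(\phi^0_{22}+\psi_{22})\psi_3^2+o(L)<0.$$

*Step 3: $\theta=0>\theta_0$.* By homogeneity, $\hat K_0=|\zeta|\,q(\alpha)$ for $\zeta=\xi+i\eta=|\zeta|e^{i\alpha}\ne0$. The function $q$ is even, nonnegative and lower semicontinuous. Also $q(3\pi/4)>0$, because $\hat K_0\ge\theta_0\xi$. It has a zero in $[0,\pi/2]$, since otherwise $\hat K_0\ge c\xi$ for some $c>0$.

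Take $\Lambda$ large and then $t>0$ small. The function $q-t\cosh\Lambda\alpha$ has a negative minimum $m$ on $[-3\pi/4,3\pi/4]$, attained at an interior point. Put $\varphi=t\cosh\Lambda\alpha+m$. The law $K'=|\zeta|\varphi(\alpha)$ touches $\hat K_0$ from below at a point with $|\zeta|=1$. At that point, with $H=t\cosh\Lambda\alpha$,
$$0\le\varphi\le H,\qquad|\varphi'|\le\Lambda H,\qquad K'_{\xi\xi}+\kappa K'_{\eta\eta}=(\Lambda^2H+\varphi)(\sin^2\alpha+\kappa\cos^2\alpha).$$
For small $t$, $d^2+\eta^2$ is bounded below there. Thus $\mathcal DK'\ge c\Lambda^2H-C\Lambda H>0$, with $c,C$ depending only on $p$. This contradicts Lemma 7. ∎

### 5.3. A law that improves itself

**Lemma 9.** *There are $\eta_0\ge2$ and $\sigma\in(1,2]$, depending only on $p$, such that the law $K_1=\kappa\xi-1$ on $\{|\eta|<\eta_0\}$ satisfies*
$$\hat K_1\ge\kappa\xi-(2|\eta|/\eta_0)^\sigma.$$

**Proof.** The symmetry $w\mapsto w+cu$ gives $\hat K_1=\kappa\xi-\hat d(\eta)$, where $\hat d\le1$ is upper semicontinuous. Put $\eta_1=\eta_0/2$, and for $t>0$ let
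$$R=\sqrt{t^2+\eta^2},\qquad q=(R/\eta_1)^\sigma,\qquad d_t=t+q.$$
If the claim fails, then $\hat d(\eta)\ge d_t(\eta)$ for some $t>0$ and some $\eta$. All such pairs have $R\le\eta_1$. For the largest such $t$, the function $d=d_t$ touches $\hat d$ from above.

At the touching point $q\le R/\eta_1$ and $d\le2R$. Since $d''=\sigma q\,(t^2+(\sigma-1)\eta^2)R^{-4}$, we obtain
$$d\,d''\le4/\eta_1,\qquad\eta^2d''\le2(\eta_1^{-1}+\sigma-1)\,d.$$
If $\eta_1$ is large and $\sigma$ is close to $1$, then
$$\mathcal D(\kappa\xi-d)=\kappa d(1+d'^2)-\tfrac12\big(\kappa d^2+\tfrac14p^2\eta^2\big)d''>0.$$
This contradicts Lemma 7. ∎

## 6. Proposition 3 for $p<\infty$

For a state of the exact system with $z\cdot y>0$, write
$$\lambda=z\cdot y/|z|^2,\qquad\vartheta=|y-\lambda z|/(\lambda|z|).$$
The substitution $v=\lambda_0(u+hw)$ turns the $h$-system into the exact system, with
$$\lambda=\lambda_0(1+h\xi),\qquad\vartheta=\frac{h\eta}{1+h\xi},\qquad\Delta_pv=\lambda_0^\kappa(\mu+h\nu).$$
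A $K$-particle of ratio $R$ becomes a particle for the law $\lambda_0^\kappa(1+hK)$, of ratio $\lambda_0^\kappa(1+hR)$.

Fix $s\in(0,1/2)$ with $(2s)^\sigma<s/2$. One more smallness condition on $s$, depending only on $n,p,\gamma$, is imposed in Step 4.

**Step 1: passing from $h$ to $sh$.** Consider the exact law $(1-h)\lambda^\kappa$ on $\{\vartheta<h\eta_0,\ \lambda\in I\}$, where $I$ is an open interval. Under the substitution it becomes
$$h^{-1}\big((1-h)(1+h\xi)^\kappa-1\big),$$
which tends to $K_1$ as $h\to0$. Lemma 9 gives $\hat K_1>-s/2$ on the compact set $\{|z|=1,\ \xi=0,\ \eta\le s\eta_0\}$.

By stability, there are $C_s\geq1$ and $h_s>0$ such that the following holds for $h\le h_s$. At every exact state with
$$|z|=1,\qquad\lambda=\lambda_0\in[1,2],\qquad\vartheta\le sh\eta_0,$$
this law has a particle of size at most $C_s/h$ and ratio at least $(1-sh/2)\lambda_0^\kappa$, provided $I$ contains the $2C_sh$-neighbourhood of $\lambda_0$.

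**Step 2: reaching the true equation.** Let $J_{-1}=(|y|/|z|)^{\theta_0}$. Under the substitution with $\lambda_0=1$ and $h=\varepsilon$, this law tends to $K_0$ as $\varepsilon\to0$. Given $\delta>0$, Lemma 8 gives $\hat K_0>\kappa\xi-\delta$ on the compact set $\{|z|=1,\ 1\le\xi\le4,\ \eta\le1\}$.

Fix $\varepsilon$ sufficiently small in terms of $\delta$. By stability, at all exact states with
$$|z|=1,\qquad1+\varepsilon\le\lambda\le1+4\varepsilon,\qquad\vartheta\le\varepsilon/2,$$
there are $J_{-1}$-particles of bounded size and ratio at least $(1-2\delta\varepsilon)\lambda^\kappa$.

**Step 3: a chain of laws.** Set
$$\lambda_-=1+2\varepsilon,\qquad\lambda_+=1+3\varepsilon,\qquad h_i=3\delta\varepsilon s^i\quad(i\ge0).$$
Choose $\delta$ so that $4C_sh_0\le\varepsilon$ and $h_0\eta_0\le\varepsilon/2$. Then choose $\varepsilon\le1/4$ so that Step 2 applies, $h_0\le h_s$, and $\lambda^{\theta_0}\ge1/2$ on $[\lambda_-,\lambda_+]$. Define
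$$J_i=(1-h_i)\lambda^\kappa\quad\text{on}\quad\mathcal O_i=\big\{\vartheta<h_i\eta_0,\ \operatorname{dist}(\lambda,[\lambda_-,\lambda_+])<4C_sh_i\big\}.$$
By Steps 1 and 2, every state of $\mathcal O_i$ with $|z|=1$ carries a $J_{i-1}$-particle of ratio at least $J_i+h_i/3$ and size at most $C_*/h_i$. Here $C_*$ is independent of $i$. If $M\ge C_*/h_i$, homogeneity gives such particles, of size at most $M^C$, whenever $1/M\le|z|\le M$. The exponent $C$ depends only on $n,p,\gamma$.

**Step 4: iteration.** On $\Omega_k$ the pair $U_0=e^k(u_0,v_0)$ has $\vartheta=0$ and $\lambda\in[\lambda_-,\lambda_+]$. Since $r^{n-1}(u_0')^\kappa=e^{-\kappa t}$,
$$\Delta_pu_0=\kappa r^{-n-1}e^{-\kappa t},\qquad\Delta_pv_0=(1-\beta)\lambda^\kappa\Delta_pu_0.$$
Let $N\geq0$ be the least index with $h_N\le\frac12(k+1)^{-2}$. Then $U_0$ $M_0$-obeys $J_N$ for some $M_0\ge C_*/h_N$ with $\log M_0=O(\log k)$. We may also assume $\Delta_pv_0=0$ within distance $1/M_0$ of $\partial\Omega_k$, because $\beta=1$ there.

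Suppose that $0\le i\le N$ and $M\ge M_0$. Suppose that $U$ $M$-obeys $J_i$ in $\Omega_k$ and equals $U_0$ within distance $1/M$ of the boundary. In that boundary layer $\nu=0$, so the margin for $J_{i-1}$ is at least $1/(2M)$. Together with Step 3, this verifies the hypotheses of Lemma 5 for $J_{i-1}$, with parameter $M^C$.

We obtain a pair with the same properties for $(i-1,M^{b_*})$ in place of $(i,M)$. The exponent $b_*\geq2$ depends only on $n,p,\gamma$, and in particular not on $s$. We may therefore require $s\le b_*^{-4}$ from the start.

After $N+1$ insertions we have a pair $(u,v)$ that equals $U_0$ near $\partial\Omega_k$ and $M$-obeys $J_{-1}$. Since $N\le2\log k/\log(1/s)+O(1)$,
$$\log M=b_*^{N+1}\log M_0=O(k^{1/2}\log k)=o(k).$$
Finally,
$$G[u]=|Du|^{-\theta_0}\mu,\qquad G[u]-G[v]=|Dv|^{-\theta_0}(J_{-1}\mu-\nu).$$
So (2.1) holds with $M_k=M^C$. This proves Proposition 3 in cases (a) and (b), and completes the proof of Theorem 1. ∎
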